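\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage[all,cmtip]{xy}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\colim}{colim}
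\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\nis}{\mathrm{Nis}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\bl}{\mathrm{bl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\HH}{\mathscr H}

\begin{document}

\title[A valuative criterion in unstable motivic homotopy theory]{A valuative criterion in unstable motivic homotopy theory and applications to the cdh topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic zero, we prove that a map of presheaves of spaces which is $n$-connective on henselian valuation rings remains $n$-connective on all fields after motivic localization. It follows that the Nisnevich and cdh motivic localizations agree on every field, and that the two unstable motivic categories have the same connected objects. This removes the suspension from Voevodsky's comparison theorem. Over an arbitrary field, we answer the question of Morel and Voevodsky on the smooth blow-up square: it is a homotopy pushout for every $\A^1$-connected variety, but not in general. Over a perfect field of positive characteristic, we obtain the comparison for the first two homotopy sheaves unconditionally.
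\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field and $\cX$ a presheaf of spaces on the category $\Sm_k$ of smooth $k$-schemes. Since the work of Morel \cite{Mor05,Mor12}, the motivic localization $L\cX$ has been studied through its values $L\cX(K)$ on field extensions $K/k$. The unstable coniveau spectral sequence and the Gersten resolutions of D\'eglise and Pawar \cite{DP24} give a general form to this method. The spaces $L\cX(K)$ are themselves hard to reach. They result from an infinite iteration, which involves the values of $\cX$ on henselian local rings of every dimension.

One may therefore ask which local data determine them. The values of $\cX$ on fields do not, as the map $\{0\}\sqcup\Gm\to\A^1$ shows. Our main result is that the values on henselian valuation rings do (Theorem~\ref{thm:main} and Corollary~\ref{cor:char0} in the main text).

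\begin{theorem}\label{thm:A}
Let $k$ be a field of characteristic zero, $1\le n\le\infty$, and $f:\cX\to\cY$ a map of presheaves of spaces on $\Sm_k$. Assume that $\cX(\cO)\to\cY(\cO)$ is $n$-connective for every henselian valuation ring $\cO\supset k$.
\begin{enumerate}
\item For every field $K\supset k$, the map $L\cX(K)\to L\cY(K)$ is $n$-connective.
\item If $\cY$ is $\A^1$-connected, then $Lf$ is $n$-connective. In particular, for $n=\infty$, the map $f$ is an $\A^1$-weak equivalence.
\end{enumerate}
\end{theorem}

No hypothesis is made on fundamental groups. For $\cY=*$ this strengthens Morel's unstable connectivity theorem, whose hypothesis concerns all henselian local rings of smooth schemes.

Henselian valuation rings are the points of the cdh topology \cite{GK15}. Let $\HH(k)$ be the Morel--Voevodsky category, and let $\HH_{\cdh}(k)$ be its analogue for all schemes of finite type and the cdh topology, with localization functor $L_{\cdh}$. Under resolution of singularities, Voevodsky proved that the pointed version of $\HH(k)\to\HH_{\cdh}(k)$ is a localization, and that the maps it inverts become equivalences \emph{after one suspension} \cite[Theorem 4.2]{Voe10}. Such a statement does not compare the homotopy sheaves of a space in the two theories. We obtain the following (Theorem~\ref{thm:cdh} and Corollary~\ref{cor:equiv}).

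\begin{theorem}\label{thm:B}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item For every presheaf of spaces $\cX$ on $k$-schemes of finite type and every field $K\supset k$, the canonical map $L(\cX|_{\Sm_k})(K)\to L_{\cdh}\cX(K)$ is an equivalence.
\item The functor $\HH(k)\to\HH_{\cdh}(k)$ restricts to an equivalence between the full subcategories of connected objects.
\end{enumerate}
\end{theorem}

The suspension in Voevodsky's theorem comes from the blow-up square of a smooth closed subscheme $Z$ in a smooth scheme $X$:
\begin{equation}\label{eq:square}
\vcenter{\xymatrix@=14pt{E\ar[r]\ar[d]&\Bl_ZX\ar[d]\\ Z\ar[r]&X.}}
\end{equation}
Morel and Voevodsky showed that its suspension is a homotopy pushout, and left open whether the square itself is one \cite[\S3, Proposition 2.29 and Remark 2.30]{MV99}. The answer is as follows (Theorems~\ref{thm:excision} and~\ref{thm:square}, Example~\ref{ex:counter}).

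\begin{theorem}\label{thm:C}
Let $k$ be an arbitrary field.
\begin{enumerate}
\item Every connected motivic space takes \eqref{eq:square} to a pullback square.
\item If $X$ is $\A^1$-connected, then \eqref{eq:square} is a pushout in $\HH(k)$.
\item For the blow-up of $\Gm\times\A^1$ at $(1,0)$, it is not a pushout in $\HH(k)$.
\end{enumerate}
\end{theorem}

The failure in (3) is visible on a henselian discrete valuation ring. So one cannot replace fields by discrete valuation rings in the conclusions of Theorems~\ref{thm:A}(1) and~\ref{thm:B}(1), and one cannot drop connectedness from their second parts.

Here are three consequences for singular varieties, which we view as presheaves on $\Sm_k$ (see Section~\ref{sec:singular}).

\begin{corollary}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item A strongly $\A^1$-invariant sheaf of groups $\cG$ extends to a cdh sheaf $\overline\cG$ such that $H^1_{\cdh}(-,\overline\cG)$ is $\A^1$-invariant on all varieties and equals $H^1_{\nis}(-,\cG)$ on smooth ones.
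\item Every pointed $\A^1$-connected variety is a compact pointed motivic space.
\item For $n\ge1$ and any compactification $X$ of $\A^n$ with boundary $D$, the quotient $X/D$ is $\A^1$-weakly equivalent to the sphere $S^{2n,n}$.
\end{enumerate}
\end{corollary}

In positive characteristic we do not obtain the full Theorems~\ref{thm:A} and~\ref{thm:B}. The proof of $n$-connectivity uses principalization of ideals, but only in dimension at most $n$. The work of Cossart and Piltant \cite{CP08} therefore gives an unconditional result in low degrees (Theorem~\ref{thm:cdh}).

\begin{theorem}
Let $k$ be a perfect field and $\cX$ a pointed presheaf of spaces on $k$-schemes of finite type. The map $L(\cX|_{\Sm_k})\to(L_{\cdh}\cX)|_{\Sm_k}$ induces isomorphisms on the Nisnevich sheaves $\pi_1$ and $\pi_2$, and an epimorphism on $\pi_3$.
\end{theorem}

After $\PP^1$-stabilization, cdh descent and the comparison of the two categories are known without resolution of singularities, by Cisinski \cite{Cis13} and Khan \cite{Kha23}. The argument of Morel and Voevodsky, like its variant for sheaves of spectra in \cite[Proposition 2.2]{AHI25}, passes from the blow-up of a zero section to an \'etale neighborhood by a cancellation. For spaces, this controls only the fiber of a restriction map over the base point.

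Our proof has two main steps. The first supplies the missing assertion on connected components. We use Gabber's extension to a relative projective line, in the form of \cite{CHK97} and \cite[\S4.1]{DP24}, to move the support of a non-abelian class onto a smooth subscheme. The class can then be transported to a linear model. The second step removes connectedness. We apply the first step to the fibers of $Lf$ over rational points, which are connected by an estimate along the coniveau filtration. These fibers can be computed before localizing, because $L$ is locally cartesian \cite{Hoy17}.

\section*{Plan of this work}

Section~\ref{sec:excision} proves blow-up excision for connected motivic spaces. Section~\ref{sec:coniveau} establishes the coniveau estimate and completes the proof of Theorem~\ref{thm:C}. Both sections work over any field. Section~\ref{sec:criterion} proves the valuative criterion, and Section~\ref{sec:cdh} applies it to the cdh topology. The appendix recalls a local-to-global lemma for Nisnevich sheaves.

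\section*{Notation}

Presheaves take values in spaces, and limits and colimits are understood in the $\infty$-categorical sense. We write $\Sch_k$ for the category of separated $k$-schemes of finite type and $\Sm_k$ for its subcategory of smooth schemes. The henselization of $X$ at a point $x$ is denoted by $X^h_x$.

For $n\ge0$, a space is \emph{$n$-connective} if it is non-empty and its $\pi_i$ is trivial for $i<n$. For $n<0$ the condition is vacuous, and $\infty$-connective means contractible. A map is $n$-connective if all its fibers are. For Nisnevich sheaves these terms refer to the stalks, and \emph{connected} means $1$-connective. A point of a pointed space is \emph{null} if it lies in the component of the base point.

\section{Blow-up excision for connected motivic spaces}\label{sec:excision}

\subsection{Recollections on motivic localization}

\begin{notation}
We evaluate a presheaf $\cX$ on $\Sm_k$ at any quasi-compact separated $k$-scheme by left Kan extension. This extension takes cofiltered limits with affine transition maps to colimits. A scheme is \emph{pro-smooth} if it is such a limit of objects of $\Sm_k$, and a ring is \emph{ind-smooth} if it is a filtered colimit of smooth $k$-algebras.

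Evaluation at a pro-smooth scheme commutes with colimits and finite limits of presheaves. Excision for Nisnevich squares and $\A^1$-invariance pass from smooth to pro-smooth schemes. Evaluation at a henselian local ring inverts Nisnevich-local equivalences.
\end{notation}

\begin{notation}\label{num:L}
A \emph{motivic space} is an $\A^1$-invariant Nisnevich sheaf on $\Sm_k$. A presheaf $\cX$ is \emph{$\A^1$-connected} if $L\cX$ is connected. A connected motivic space has a $k$-point, since its space of $k$-points is one of its stalks. We put $\Sing\cX=|\cX(-\times\Delta^\bullet_k)|$, and use the following standard facts.
\begin{enumerate}[label=(L\arabic*)]
\item Motivic spaces are stable under limits and filtered colimits of presheaves, and $L\cX=\colim_i(\Sing L_{\nis})^i\cX$.
\item If $\cB$ is a motivic space with a $k$-point and $\cX\to\cB$ is a map of presheaves, then $L(\cX\times_\cB *)\simeq L\cX\times_\cB *$. See \cite[Proposition 3.15]{Hoy17}.
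\item Let $K/k$ be an ind-smooth field extension, and put $\cX_K(U)=\cX(U)$ for $U\in\Sm_K$. Then $(L\cX)_K\simeq L(\cX_K)$.
\end{enumerate}
Both (L2) and (L3) follow from (L1), as the operations concerned commute with $L_{\nis}$, with $\Sing$ and with filtered colimits.
\end{notation}

We also need the unstable Gersten property in its lowest degree.

\begin{lemma}[Morel]\label{lm:morel}
Let $1\le n\le\infty$. If $\cE$ is a motivic space such that $\cE(K)$ is $n$-connective for every finitely generated separable extension $K/k$, then $\cE$ is $n$-connective.
\end{lemma}

\begin{proof}
Choose a point of $\cE(k)$. The case $n=1$ is \cite[Lemma 6.1.3]{Mor05}, with \cite{HK20} for finite fields. It is also the line $q=0$ of the Gersten theorem of \cite[\S4.1]{DP24}. In general, apply this case to $\Omega^j\cE$ for $0\le j<n$.
\end{proof}

\subsection{A presentation lemma}

The next lemma is a henselian form of Gabber's presentation lemma, obtained by the classical change of variables in Weierstrass preparation. What matters here is that the change of variables fixes a given smooth hypersurface pointwise.

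\begin{lemma}\label{lm:presentation}
Let $S$ be a smooth $k$-scheme, $s\in S$ and $\Sigma=S^h_s$. Let $t$ be the coordinate of $\A^1$, let $T$ be the henselization of $S\times\A^1$ at $(s,0)$, and let $h\in\cO(T)$ be a non-zero non-unit.

There is a $k$-automorphism $\theta$ of $T$, fixing $t$ and inducing the identity on $V(t)$, with the following property. For a cofinal family of affine Nisnevich neighborhoods $U$ of $(s,0)$ in $\A^1_\Sigma$, the function $\theta^*h$ is defined on $U$, its zero scheme maps isomorphically onto a closed subscheme $D\subset\A^1_\Sigma$ finite over $\Sigma$, and this zero scheme is the inverse image of $D$.
\end{lemma}

\begin{proof}
Choose \'etale coordinates $y_1,\dots,y_m$ on $S$ near $s$, and put $\kappa=\kappa(s)$. The completed local ring of $(S\times\A^1)_\kappa$ at the canonical rational point above $(s,0)$ is $\kappa[[u_1,\dots,u_m,t]]$, where $u_i=y_i-y_i(s)$. It is faithfully flat over $\cO(T)$, so the image $H$ of $h$ is non-zero. The elements $u_m-t^N$, $N\ge1$, are pairwise non-associated primes, and only finitely many of them divide $H$. By induction on $m$, there are integers $N_i\ge1$ such that
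\[
H(t^{N_1},\dots,t^{N_m},t)\ne0.
\]
The automorphism $y_i\mapsto y_i+t^{N_i}$, $t\mapsto t$ of $\A^{m+1}$ is the identity on $V(t)$. By the lifting property of \'etale maps over henselian local rings, it lifts uniquely to an endomorphism $\theta$ of $T$ that is the identity on the closed point. Uniqueness shows that $\theta$ is invertible and is the identity on $V(t)$. The restriction of $\theta^*h$ to the closed fiber of $T\to\Sigma$ has the non-zero expansion displayed above.

Let $U$ be an affine Nisnevich neighborhood of $(s,0)$ in $\A^1_\Sigma$ on which $\theta^*h$ is defined. Its zero scheme is quasi-finite over $\Sigma$ at the distinguished point. As $\Sigma$ is henselian, that point lies in an open and closed subscheme $D'$ of the zero scheme which is local and finite over $\Sigma$. We remove the rest of the zero scheme from $U$.

The map $D'\to\A^1_\Sigma$ is finite and unramified, with trivial residue extension at the closed point. By Nakayama's lemma it is a closed immersion, with image $D$ say. The separated \'etale map $U\times_{\A^1_\Sigma}D\to D$ has the section $D'$, which is open and closed. We remove its complement from $U$, and finally pass to an affine open neighborhood of the distinguished point. This neighborhood contains the local scheme $D'$.
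\end{proof}

\subsection{The excision theorem}

\begin{notation}
For a smooth closed pair $(X,Z)$, we write $P(X,Z)=\Bl_ZX\sqcup_EZ$ for the pushout in presheaves. A presheaf is \emph{excisive} if it is a Nisnevich sheaf and takes all squares \eqref{eq:square} to pullback squares. We denote by $L_{\bl}$ the localization onto excisive presheaves, and call the maps it inverts \emph{blow-up equivalences}. They form the strongly saturated class generated by the Nisnevich-local equivalences and the maps $P(X,Z)\to X$.
\end{notation}

\begin{theorem}\label{thm:excision}
Over any field, every connected motivic space $\cE$ is excisive.
\end{theorem}

\begin{proof}
Fix a base point of $\cE$. For a pair $(W,Z_W)$ obtained from a smooth closed pair by a pro-\'etale base change, with exceptional divisor $E_W$, consider the pointed map
\[
\beta_W:\cE(W)\longrightarrow\cQ(W):=\cE(\Bl_{Z_W}W)\times_{\cE(E_W)}\cE(Z_W).
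\]
Both sides satisfy Nisnevich excision, and $\beta_W$ is an equivalence if $Z_W$ is empty. By Lemma~\ref{lm:local-global}, it is enough to show that $\beta_T$ is an equivalence for $T=X^h_x$, where $(X,Z)$ is any smooth closed pair and $x\in Z$. The case of codimension zero is trivial. By the local structure of smooth pairs \cite[\S3, Lemma 2.28]{MV99}, we may assume that $Z$ is the zero section of $X=Z\times\A^c$, with $c\ge1$.

Put $B=Z^h_x$ and $S=Z\times\A^{c-1}$. Let $\Sigma$ be the henselization of $S$ at $(x,0)$, and let $t$ be the last coordinate. The schemes $T$, $\A^c_B$, $\A^1_\Sigma$ and $\PP^1_\Sigma$ are all considered with the center $B$, embedded as the zero section.

\smallskip\noindent\emph{Step 1: the linear model.}
The blow-up of $\A^c_B$ along $B$ is a line bundle over its exceptional divisor. Hence $\cQ(\A^c_B)\simeq\cE(B)$, and $\beta_{\A^c_B}$ is an equivalence. As $\cE(B)$ is a stalk of $\cE$, the space $\cQ(\A^c_B)$ is connected.

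\smallskip\noindent\emph{Step 2: the fiber over the base point.}
This step is the argument of Morel and Voevodsky. Let $\Phi(W)$ be the fiber of $\beta_W$ over the base point. It satisfies Nisnevich excision and is contractible when $Z_W$ is empty. So $\Phi(U)\simeq\Phi(\A^c_B)\simeq*$ for every \'etale map $U\to\A^c_B$ that is an isomorphism over $B$. As $B$ is henselian local, $T$ is a cofiltered limit of such schemes $U$. Thus $\Phi(T)\simeq*$, and it remains to prove that $\cQ(T)$ is connected.

\smallskip\noindent\emph{Step 3: extension to the projective line.}
Let $\xi\in\cQ(T)$. Since $\cE$ is connected, $\xi$ is null at the generic point of $T$. It is therefore null on $T-V(h)$ for some non-zero $h$, which we take divisible by $t$. The automorphism $\theta$ of Lemma~\ref{lm:presentation} is the identity on $V(t)\supset B$. So it is an automorphism of the pair $(T,B)$, and acts on the pointed space $\cQ(T)$. We may replace $(\xi,h)$ by $(\theta^*\xi,\theta^*h)$.

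Choose $U$ and $D$ as in that lemma, with $U$ small enough that $\xi$ comes from a point of $\cQ(U)$ which is null outside $D$. Note that $B\subset D$. Being finite over $\Sigma$, the scheme $D$ is closed in $\PP^1_\Sigma$, and it misses the section at infinity. The schemes $U$ and $\PP^1_\Sigma-D$ form a Nisnevich square over $\PP^1_\Sigma$. Gluing with the base point, we obtain
\[
\bar\xi\in\cQ(\PP^1_\Sigma)
\]
which restricts to $\xi$ on $T$ and is null on $\PP^1_\Sigma-D$.

\smallskip\noindent\emph{Step 4: moving the support.}
Put $\Sigma^\circ=\Sigma-B$. The center does not meet $\PP^1_{\Sigma^\circ}$, so $\bar\xi$ restricts to a point of $\cE(\PP^1_{\Sigma^\circ})$. This point is null along the section $\infty$. By $\A^1$-invariance on $\PP^1-\{0\}$ it is null along the section $1$, and hence on $\A^1_{\Sigma^\circ}$. In other words, the restriction of $\bar\xi$ to $\A^1_\Sigma$ is null outside $\A^1_B$.

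Now $\Sigma$ is a cofiltered limit of affine \'etale schemes $\Sigma_\lambda\to\A^{c-1}_B$ that are isomorphisms over $B$. For a suitable $\lambda$, the restriction of $\bar\xi$ comes from a point of $\cQ(\A^1_{\Sigma_\lambda})$ which is null outside $\A^1_B$. The schemes $\A^1_{\Sigma_\lambda}$ and $\A^c_B-\A^1_B$ form a Nisnevich square over $\A^c_B$. Gluing once more with the base point, we find that $\xi$ is the restriction of a point of $\cQ(\A^c_B)$. By Step 1, it is null.
\end{proof}

\begin{corollary}\label{cor:yoneda}
A blow-up equivalence between $\A^1$-connected presheaves is an $\A^1$-weak equivalence.
\end{corollary}

\begin{proof}
By the theorem, it induces an equivalence on spaces of maps to every connected motivic space. Apply the Yoneda lemma in the category of connected motivic spaces.
\end{proof}

\section{Connectivity and the coniveau filtration}\label{sec:coniveau}

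\subsection{An estimate for the motivic localization}

\begin{definition}
Let $m\ge0$. A map $f$ of presheaves on $\Sm_k$ is \emph{coniveau $m$-connective} if $f(X^h_x)$ is $(m-c)$-connective for every smooth scheme $X$ and every point $x\in X$ of codimension $c$.
\end{definition}

There is no condition in codimension greater than $m$. In particular, a map which is an equivalence on all the schemes $X^h_x$ of dimension at most $m$ is coniveau $m$-connective.

The next proof balances the dimension of an algebraic simplex against its simplicial degree. Counts of this kind are familiar from connectivity theorems over a base; see for instance \cite{Dru22}.

\begin{proposition}\label{prop:coniveau}
If $f$ is coniveau $m$-connective, so is $Lf$. In particular, $Lf(K)$ is $m$-connective for every finitely generated separable extension $K/k$.
\end{proposition}

\begin{proof}
The property is preserved by $L_{\nis}$ and by filtered colimits. By (L1), it suffices to prove it for $\Sing f$ when $f$ is a map of Nisnevich sheaves.

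Let $x\in X$ have codimension $c$, and let $(U,u)$ be a Nisnevich neighborhood of $x$. The scheme $W=\Spec\cO_{U,u}\times\Delta^j_k$ has dimension $c+j$. The stalk of $f$ at a point of codimension $e$ of an \'etale $W$-scheme is $(m-e)$-connective. Lemma~\ref{lm:local-global}, applied to the fibers of $f$ over $W$, shows that $f(W)$ is $(m-c-j)$-connective. Passing to the colimit over $(U,u)$, the same holds for $f(X^h_x\times\Delta^j_k)$.

A map of simplicial spaces which is $(r-j)$-connective in each degree $j$ has an $r$-connective realization \cite[Lemma 2.4]{ERW19}. Hence $(\Sing f)(X^h_x)$ is $(m-c)$-connective.
\end{proof}

\subsection{Valuative equivalences and connected components}

\begin{definition}
A \emph{test ring} is an ind-smooth $k$-algebra which is a henselian valuation ring, fields being allowed. A map $f$ of presheaves on $\Sm_k$ is a \emph{valuative equivalence} if $f(\cO)$ is an equivalence for every test ring $\cO$.
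\end{definition}

In characteristic zero, every valuation ring containing $k$ is ind-smooth, by Zariski's local uniformization. Valuative equivalences form a strongly saturated class, which contains the Nisnevich-local equivalences.

Recall that an \emph{abstract blow-up} in $\Sch_k$ consists of a closed subscheme $Z\subset Y$ and a proper map $Y'\to Y$ which is an isomorphism over $Y-Z$. We put $E=Z\times_YY'$. The following is well known; compare \cite{GK15}.

\begin{lemma}\label{lm:abstract}
For every abstract blow-up, the map of presheaves $Y'\sqcup_EZ\to Y$ on $\Sm_k$ is a valuative equivalence. In particular, blow-up equivalences are valuative equivalences.
\end{lemma}

\begin{proof}
Let $\cO$ be a test ring. As $E(\cO)\to Y'(\cO)$ is injective, the value of the pushout is the set $Z(\cO)\sqcup(Y'(\cO)-E(\cO))$. An $\cO$-point of $Y$ which does not factor through $Z$ has its generic point in $Y-Z$. It lifts uniquely to $Y'$, by the valuative criterion of properness.
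\end{proof}

\begin{proposition}\label{prop:pi0}
Let $\cX\to\cY$ be a valuative equivalence. For every finitely generated separable extension $K/k$, the map $\pi_0L\cX(K)\to\pi_0L\cY(K)$ is bijective. Moreover, $\cX$ is $\A^1$-connected if and only if $\cY$ is.
\end{proposition}

\begin{proof}
A scheme $X^h_x$ of dimension at most $1$ is the spectrum of a test ring. So the map is coniveau $1$-connective. Apply Proposition~\ref{prop:coniveau}, and then Lemma~\ref{lm:morel}.
\end{proof}

For proper schemes, the principle that curves control $\A^1$-connected components over fields goes back to Asok and Morel \cite[\S2.4]{AM11}.

\subsection{The question of Morel and Voevodsky}

\begin{theorem}\label{thm:square}
Let $(X,Z)$ be a smooth closed pair over any field. If $X$ is $\A^1$-connected, then $P(X,Z)\to X$ is an $\A^1$-weak equivalence.
\end{theorem}

\begin{proof}
By Lemma~\ref{lm:abstract} and Proposition~\ref{prop:pi0}, the presheaf $P(X,Z)$ is $\A^1$-connected. Corollary~\ref{cor:yoneda} applies.
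\end{proof}

The following example is elementary. It is close in spirit to the study of blown-up ruled surfaces by Balwe and Sawant \cite{BS22}.

\begin{example}\label{ex:counter}
Let $X=\Spec k[u^{\pm1},z]$, $Z=V(u-1,z)$ and $P=P(X,Z)$. We define a presheaf of sets $F$ taking finite disjoint unions to products. For $V$ smooth and connected, put
\[
F(V)=\{*\}\sqcup\{(a,C)\mid a\in\cO(V)^\times,\ a\ne1,\ C\text{ a divisor with }0\le C\le\dv(a-1)\}.
\]
The restriction of $(a,C)$ to a connected smooth scheme is $*$ if $a$ restricts to $1$, and is given by pullback otherwise. The element $*$ restricts to $*$. Units and effective Cartier divisors satisfy \'etale descent, and a non-empty \'etale $V$-scheme dominates $V$. So $F$ is a Nisnevich sheaf. A unit $a$ on $V\times\A^1$ comes from $V$, and so do the components of $\dv(a-1)$. So $F$ is a motivic space.

The section $(u,E)\in F(\Bl_ZX)$ restricts to $*$ on $E$. It defines a map $P\to F$, and hence $LP\to F$. Let $T$ be the henselization of $\Gm$ at $1$. The two maps $T\to X$ given by $z=0$ and $z=1$ are $\A^1$-homotopic. Both lift to the blow-up, and their images in $F(T)$ are $(u,\dv(u-1))$ and $(u,0)$. These are distinct, so
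\[
\pi_0LP(T)\longrightarrow\pi_0LX(T)
\]
is not injective. Thus \eqref{eq:square} is not a pushout in $\HH(k)$. As it is one in $\HH_{\cdh}(k)$, the functor $\HH(k)\to\HH_{\cdh}(k)$ is not conservative.
\end{example}

\section{The valuative criterion}\label{sec:criterion}

\subsection{Excisive presheaves and valuation rings}

\begin{notation}
In this section $k$ is perfect. Let $W$ be the spectrum of a local ring of a smooth $k$-scheme. A \emph{model} of $W$ is a $W$-scheme obtained by a finite sequence of blow-ups with regular nowhere dense centers. Since $k$ is perfect, such a sequence spreads out to a sequence of blow-ups of smooth closed pairs. Excisive presheaves therefore take its blow-up squares to pullback squares.

For $1\le n\le\infty$, consider the condition:
\begin{itemize}
\item[$(\mathrm P_n)$] If $\dim W\le n$, every non-zero ideal of $\cO(W)$ becomes invertible on some model of $W$.
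\end{itemize}
Condition $(\mathrm P_\infty)$ holds in characteristic zero \cite[Main Theorem II]{Hir64}. Condition $(\mathrm P_3)$ always holds. It is classical in dimension at most two, and in dimension three it is the principalization theorem for excellent regular schemes of \cite[Proposition 4.4]{CP08}; see also \cite[\S4]{CP19}.
\end{notation}

The next proposition is a version in bounded dimension of the comparison of sites in \cite[\S4]{Voe10}. We prove it by Zariski's compactness argument.

\begin{proposition}\label{prop:detect}
Assume $(\mathrm P_n)$. A valuative equivalence $f:\cA\to\cB$ between excisive presheaves is an equivalence on every scheme $X^h_x$ of dimension at most $n$.
\end{proposition}

\begin{proof}
We use induction on the dimension $d\le n$. Since $\cO(X^h_x)$ is a filtered colimit of $d$-dimensional local rings of smooth schemes, it suffices to show that $f(W)$ is an equivalence for the spectrum $W$ of such a ring.

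Consider a lifting problem of an inclusion of spaces $\partial\Delta^j\to\Delta^j$, $j\ge0$, against $f(W)$. For a pro-smooth $W$-scheme $V$, let $\cN(V)$ be the space of solutions of the induced problem over $V$. The functor $\cN$ satisfies Nisnevich and blow-up excision, and takes cofiltered limits of affine schemes to colimits. It is contractible on test rings. Suppose, for a contradiction, that $\cN(W)$ is empty.

The centers and exceptional divisors used to build a model have dimension less than $d$. By induction and Lemma~\ref{lm:local-global}, $\cN$ is contractible on them. Thus $\cN(W')\simeq\cN(W)=\varnothing$ for every model $W'$. Put
\[
I(W')=\{w\in W'\mid\cN((W')^h_w)=\varnothing\}.
\]
By induction, the stalks of $\cN$ in codimension less than $d$ are contractible. So $I(W')$ consists of points of codimension $d$, which are closed. It is non-empty, since otherwise Lemma~\ref{lm:local-global} would give a point of $\cN(W')$.

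The set $I(W')$ is also finite. Indeed, if $w\notin I(W')$, then $\cN$ has a section over a Nisnevich neighborhood of $w$. This neighborhood splits over a dense open subset of $\overline{\{w\}}$, and that subset misses $I(W')$. Hence the generic points of the closure of $I(W')$ belong to $I(W')$, and so are closed points.

Each model is the blow-up of an ideal of $\cO(W)$. Applying $(\mathrm P_n)$ to products of ideals shows that the models form a directed set under domination. A map of models $W''\to W'$ sends $I(W'')$ to $I(W')$. A cofiltered limit of non-empty finite sets is non-empty, so there is a compatible family of points $w'\in I(W')$. Put
\[
R=\colim_{W'}\cO_{W',w'}.
\]
Any two non-zero elements $a,b$ of $\cO(W)$ generate an invertible ideal on some model, so $R$ contains $a/b$ or $b/a$. Thus $R$ is a valuation ring. Its henselization $R^h=\colim\cO^h_{W',w'}$ is a test ring, and $\cN(R^h)$ is empty. This is the desired contradiction.
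\end{proof}

\subsection{The fibers of a motivic localization}

\begin{theorem}\label{thm:main}
Let $k$ be a perfect field satisfying $(\mathrm P_n)$, where $1\le n\le\infty$. Let $f:\cX\to\cY$ be a map of presheaves on $\Sm_k$ which is $n$-connective on every test ring. Then the fiber of $Lf$ over every point $y\in L\cY(k)$ is an $n$-connective motivic space.
\end{theorem}

\begin{proof}
Put $\cX_y=\cX\times_{L\cY}*$ and $\cY_y=\cY\times_{L\cY}*$. The map $\cX_y\to\cY_y$ is a base change of $f$, so it is $n$-connective on test rings. By (L2), $L\cY_y$ is contractible and $L\cX_y$ is the fiber in question. We may therefore assume that $L\cY\simeq*$, and must show that $L\cX$ is $n$-connective.

Factor $f$ sectionwise as an $n$-connective map followed by an $(n-1)$-truncated map:
\[
\cX\xrightarrow{\ i\ }\cZ\xrightarrow{\ g\ }\cY.
\]
For $n=\infty$, take $\cZ=\cX$. Filtered colimits preserve both classes of maps. So $g$ is a valuative equivalence, and $i$ is coniveau $n$-connective. For $n=\infty$, the latter term means coniveau $m$-connective for all $m$.

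By Lemma~\ref{lm:abstract}, all four maps in the square
\[
\xymatrix@R=14pt@C=30pt{\cZ\ar[r]^g\ar[d]&\cY\ar[d]\\ L_{\bl}\cZ\ar[r]^{L_{\bl}g}&L_{\bl}\cY}
\]
are valuative equivalences. As $\cY$ is $\A^1$-connected, so are all four presheaves, by Proposition~\ref{prop:pi0}. Corollary~\ref{cor:yoneda} now shows that the vertical maps are $\A^1$-weak equivalences. Thus $Lg\simeq LL_{\bl}g$.

By Proposition~\ref{prop:detect}, the map $L_{\bl}g$ is coniveau $n$-connective. By Proposition~\ref{prop:coniveau}, both $Li(K)$ and $Lg(K)$ are $n$-connective for every finitely generated extension $K/k$. So $L\cX(K)$ is $n$-connective, and we conclude by Lemma~\ref{lm:morel}.
\end{proof}

\begin{corollary}\label{cor:char0}
Let $k$ have characteristic zero, let $1\le n\le\infty$, and let $f:\cX\to\cY$ be $n$-connective on all henselian valuation rings containing $k$.
\begin{enumerate}
\item The map $Lf(K)$ is $n$-connective for every field $K\supset k$.
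\item If $\cY$ is $\A^1$-connected, then $Lf$ is $n$-connective.
\item If $n=\infty$, then $\Map(\cY,\cE)\to\Map(\cX,\cE)$ is an equivalence for every connected motivic space $\cE$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) A test ring over $K$ is a test ring over $k$. So $f_K$ satisfies the hypothesis of the theorem over $K$. By (L3), the fiber of $Lf(K)$ over any point is $n$-connective.

(2) The stalks of $L\cY$ are connected, so it suffices to consider the fiber over one $k$-point.

(3) By Proposition~\ref{prop:detect}, $L_{\bl}f$ is an equivalence. By Theorem~\ref{thm:excision}, $\cE$ is excisive.
\end{proof}

\begin{example}
Suppose that $\cX$ and $\cY$ are colimits, in presheaves, of proper $k$-schemes. Their values on a valuation ring agree with their values on its fraction field. In characteristic zero, the hypothesis of the corollary can then be checked on fields. For instance, let $X_\bullet$ be a simplicial proper scheme such that $|X_\bullet(K)|$ is $n$-connective for every field $K\supset k$. Then $L|X_\bullet|$ is $n$-connective.
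\end{example}

\section{Applications to the cdh topology}\label{sec:cdh}

\subsection{The unstable comparison theorem}

\begin{notation}
Let $r$ denote restriction of presheaves from $\Sch_k$ to $\Sm_k$, and let $e$ be its fully faithful left adjoint. A presheaf on $\Sch_k$ is a cdh sheaf if and only if it takes the empty scheme to a point and takes Nisnevich squares and abstract blow-up squares to pullback squares. This is a theorem of Voevodsky; see \cite[Theorem 3.2.5]{AHW17}.

We write $a$ for cdh sheafification, and $L_{\cdh}$ for the localization onto the category $\HH_{\cdh}(k)$ of $\A^1$-invariant cdh sheaves. There is an adjunction
\[
L_{\cdh}\circ e:\HH(k)\rightleftarrows\HH_{\cdh}(k):r.
\]
For every presheaf $\cX$ on $\Sch_k$, there is a comparison map $\gamma_\cX:Lr\cX\to rL_{\cdh}\cX$. The unit of the adjunction at a motivic space $\cE$ is $\gamma_{e\cE}$.
\end{notation}

\begin{theorem}\label{thm:cdh}
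Let $\cX$ be a presheaf on $\Sch_k$.
\begin{enumerate}
\item If $k$ has characteristic zero, then $\gamma_\cX(K)$ is an equivalence for every field $K\supset k$.
\item If $k$ is perfect and satisfies $(\mathrm P_n)$, then the fiber of $\gamma_\cX$ over every $k$-point is $n$-connective. Hence, at every $k$-point of $Lr\cX$, the map $\gamma_\cX$ induces an isomorphism on the sheaves $\pi_q$ for $1\le q<n$, and an epimorphism for $q=n$ if $n$ is finite.
\end{enumerate}
In (2), one can take $n=\infty$ in characteristic zero and $n=3$ in general.
\end{theorem}

\begin{proof}
Both cdh sheaves and $\A^1$-invariant presheaves are stable under filtered colimits. So $L_{\cdh}\cX$ is the colimit of the sequence $(\cX_i)$ given by
\[
\cX\to a\cX\to\Sing a\cX\to a\Sing a\cX\to\cdots.
\]
The functor $r$ preserves colimits. By (L1), it follows that $rL_{\cdh}\cX\simeq\colim_iLr\cX_i$. By Lemma~\ref{lm:abstract}, $r$ takes cdh-local equivalences to valuative equivalences. It also commutes with $\Sing$. So each map $r\cX_i\to r\cX_{i+1}$ is a valuative equivalence or an $\A^1$-weak equivalence. Assertion (1) follows from Corollary~\ref{cor:char0}(1).

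For (2), consider the class of maps of motivic spaces whose fibers over $k$-points are $n$-connective. It contains the maps $Lr\cX_i\to Lr\cX_{i+1}$, by Theorem~\ref{thm:main}. It is also stable under composition. Indeed, let $\cA\to\cB\to\cE$ be two maps in the class, and let $y\in\cE(k)$. The fiber $\cB_y$ is $n$-connective, so it is connected and has a $k$-point. The fiber of $\cA_y\to\cB_y$ over that point is $n$-connective, hence so is $\cA_y$. Finally, a $k$-point of $\colim_iLr\cX_i$ comes from a finite stage, and the fiber of $\gamma_\cX$ over it is a filtered colimit of $n$-connective motivic spaces.
\end{proof}

An object of $\HH_{\cdh}(k)$ is \emph{connected} if its cdh sheaf of components is final.

\begin{corollary}\label{cor:equiv}
In characteristic zero, the adjunction above restricts to an equivalence between the connected objects of $\HH(k)$ and those of $\HH_{\cdh}(k)$.
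\end{corollary}

\begin{proof}
We first note that $\cF\in\HH_{\cdh}(k)$ is connected if and only if $r\cF$ is. If $\cF$ is connected, so are its values on fields, since cdh covers of a field split. Then Lemma~\ref{lm:morel} applies. The converse holds because every scheme in $\Sch_k$ has a cdh cover by smooth schemes. Resolution of singularities and induction on the dimension also show that $r$ is conservative on cdh sheaves.

Let $\cE$ be a connected motivic space. The unit $\cE\to rL_{\cdh}e\cE$ is an equivalence on fields, so its target is connected by Lemma~\ref{lm:morel}. Its fiber is contractible, so it is an equivalence. In particular, $L_{\cdh}e\cE$ is connected.

Let $\cF$ be a connected object of $\HH_{\cdh}(k)$. The unit at $r\cF$ is an equivalence. By the triangle identity, the counit at $\cF$ becomes an equivalence after applying $r$, and so is one.
\end{proof}

\begin{remark}
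For a pointed presheaf $\cX$ in characteristic zero, Theorem~\ref{thm:cdh} shows that $\Omega\gamma_\cX$ is an equivalence. On a smooth scheme, the terms $E^{p,q}_{1,c}$ of the unstable coniveau spectral sequence of \cite{DP24} are therefore the same for the two localizations when $p<q$.
\end{remark}

\subsection{Torsors and singular varieties}\label{sec:singular}

In this subsection $k$ has characteristic zero. For a connected motivic space $\cE$ and $Y\in\Sch_k$, put
\[
\overline\cE(Y)=\Map(rY,\cE).
\]
By Lemma~\ref{lm:abstract} and Corollary~\ref{cor:char0}(3), $\overline\cE$ is an $\A^1$-invariant cdh sheaf. It restricts to $\cE$ on $\Sm_k$, so it is connected.

\begin{corollary}
Let $\cG$ be a strongly $\A^1$-invariant sheaf of groups, and put $\overline\cG(Y)=\Hom(rY,\cG)$. Then $\overline\cG$ is a cdh sheaf. For $X\in\Sm_k$ and $Y\in\Sch_k$, there are natural bijections
\[
H^1_{\nis}(X,\cG)\simeq H^1_{\cdh}(X,\overline\cG),\qquad
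H^1_{\cdh}(Y,\overline\cG)\simeq H^1_{\cdh}(Y\times\A^1,\overline\cG).
\]
\end{corollary}

\begin{proof}
The Nisnevich classifying space $B\cG$ is a connected motivic space \cite[Lemma 1.5]{Bac24}. The pointed connected cdh sheaf $\overline{B\cG}$ has loop space $\overline\cG$, so it is the cdh classifying space of $\overline\cG$. Take connected components of its sections.
\end{proof}

\begin{corollary}
If $Y\in\Sch_k$ is pointed and $rY$ is $\A^1$-connected, then $LrY$ is a compact object in the category of pointed motivic spaces.
\end{corollary}

\begin{proof}
For a pointed motivic space $\cE$, let $\cE^0\subset\cE$ be the subsheaf of locally null sections. A subpresheaf of an $\A^1$-invariant presheaf is $\A^1$-invariant, so $\cE^0$ is a connected motivic space. Its formation commutes with filtered colimits, and $\Map_*(LrY,\cE)\simeq\Map_*(LrY,\cE^0)$.

It is thus enough to show that $\cE\mapsto\overline\cE(V)$ preserves filtered colimits of connected motivic spaces, for every $V\in\Sch_k$. This is clear for $V$ smooth. In general we may assume that $V$ is reduced. We then use the abstract blow-up given by a resolution of $V$, and induction on the dimension.
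\end{proof}

\begin{corollary}
Let $U\in\Sch_k$, and let $X_1,X_2$ be proper schemes containing $U$ as a dense open subscheme, with complements $D_1,D_2$. If $rX_1/rD_1$ is $\A^1$-connected, then it is $\A^1$-weakly equivalent to $rX_2/rD_2$. In particular, for $U=\A^n$ with $n\ge1$, every such quotient is $\A^1$-weakly equivalent to $S^{2n,n}$.
\end{corollary}

\begin{proof}
Let $X$ be the schematic closure of $U$ in $X_1\times X_2$, and put $D=X-U$. Each map $X\to X_i$ is an abstract blow-up with center $D_i$. By Lemma~\ref{lm:abstract}, the maps $rX/rD\to rX_i/rD_i$ are valuative equivalences. The three quotients are $\A^1$-connected by Proposition~\ref{prop:pi0}, so Corollary~\ref{cor:char0}(2) applies. For the last assertion, take $X_1=\PP^n$.
\end{proof}

\appendix
\section{A local-to-global estimate}

The following is the estimate of Clausen and Mathew for the Nisnevich topology \cite[\S3]{CM21}, expressed in terms of codimension. We include its short proof.

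\begin{lemma}\label{lm:local-global}
Let $W$ be a noetherian scheme of dimension at most $d$, let $\cF$ be a sheaf of spaces on its small Nisnevich site, and let $m\ge0$. Assume that the stalk of $\cF$ at every point of codimension $c$ of an \'etale $W$-scheme is $(m+d-c)$-connective. Then $\cF(W)$ is $m$-connective.

In particular, a map of sheaves which is an equivalence on stalks is an equivalence on sections over $W$.
\end{lemma}

\begin{proof}
We use induction on $d$, for all $m$ at once; the empty scheme starts the induction. A space is $m$-connective if and only if every map to it from $\partial\Delta^j$ extends to $\Delta^j$, for $0\le j\le m$. The sheaf of extensions of a given map $\partial\Delta^j\to\cF(W)$ satisfies the hypothesis with $m-j$ in place of $m$. So it suffices to show that $\cF(W)$ is non-empty when $m=0$.

Let $U$ be a maximal open subset over which $\cF$ has a section $s$. Suppose that $Z=W-U$ is non-empty, and let $z$ be one of its generic points. The punctured henselization $W^\circ=W^h_z-\{z\}$ maps to $U$ and has dimension at most $d-1$. Passing to colimits over Nisnevich neighborhoods of $z$, the sheaf $\cF$ induces a sheaf on $W^\circ$. Its stalks are filtered colimits of stalks of $\cF$ in the same codimension. By the induction hypothesis with $m=1$, the space $\cF(W^\circ)$ is connected.

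The stalk $\cF(W^h_z)$ is non-empty, and any of its points is homotopic to $s$ over $W^\circ$. Such a point and such a homotopy spread out to a Nisnevich neighborhood $V$ of $z$ and to $V\times_WU$ respectively. After shrinking $V$, the map $V\times_WZ_{\mathrm{red}}\to Z_{\mathrm{red}}$ is an open immersion. Then $U$ and $V$ form a Nisnevich square over an open subset containing $U$ and $z$. The sections glue, which contradicts the maximality of $U$.

For the last assertion, apply the first one to the fibers of the map, for every $m$.
\end{proof}

\end{document}
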